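\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\title[The ZK equation below the ground state]{The Zakharov--Kuznetsov equation in dimensions six and four: Initial data below the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35A01, 35B40}
\keywords{global well-posedness, scattering, ground state, Zakharov--Kuznetsov equation}

\begin{document}

\begin{abstract}
The Zakharov--Kuznetsov equation is studied in the two dimensions in which the energy or the mass is scale-invariant. For $d=6$, all data in the critical space $\dot H^1$ below the ground state are shown to generate global solutions which scatter. No symmetry is assumed, and the threshold is optimal. The proof combines i) induction on the energy, ii) weighted estimates for a minimal counterexample at low frequencies in the distinguished direction, and iii) a virial identity in four directions orthogonal to its drift. For $d=4$, global well-posedness below the mass of the ground state is obtained in $H^s$, for every $s>0$, for data which are radial in the last three variables.
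\end{abstract}
\maketitle

\section{Introduction}

We study real-valued solutions of the Zakharov--Kuznetsov equation
\begin{equation}\label{eq:ZK}
\partial_tu+\partial_{x_1}(\Delta u+u^2)=0\ \text{ in }\R\times\R^d,\qquad u(0,\cdot)=u_0 .
\end{equation}
The substitution $u\mapsto-u$ reverses the sign of the nonlinearity.

This equation goes back to \cite{ZK}, where it describes ion-acoustic waves in a magnetized plasma. For $d=1$ it reduces to the Korteweg--de Vries (KdV) equation. Smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_{\R^d}\frac12|\nabla u|^2-\frac13u^3\,dx .
\]
The scaling $u\mapsto N^2u(N^3t,Nx)$ preserves the norm of $\dot H^{s_c}$, where $s_c=\frac{d-4}2$. Thus \eqref{eq:ZK} is mass-critical if $d=4$ and energy-critical if $d=6$.

We first recall what is known. For $d=2$, Kinoshita \cite{Ki} obtained local well-posedness in $H^s$ for $s>-1/4$. For $d\ge3$, Herr and Kinoshita \cite{HK2} obtained it for all $s>s_c$, and deduced global existence for data in $H^1(\R^4)$ of small mass. At the critical regularity, the same authors \cite{HK} proved global well-posedness and scattering for \emph{small} data: in $\dot H^{s_c}$ and $H^{s_c}$ if $d\ge6$, in the Besov spaces $\dot B^{1/2}_{2,1}$ and $B^{1/2}_{2,1}$ if $d=5$, and in $\dot H^{s_c}_{\rm rad}$ and $H^{s_c}_{\rm rad}$ if $d\ge4$. The subscript indicates radial symmetry in $x'=(x_2,\dots,x_d)$. More recently, Segata \cite{Se} studied the scattering problem for $d=3$, and Correia and Kinoshita \cite{CK} proved small data scattering for the cubic equation in the plane.

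Our aim is to replace smallness by the condition that the data lie below the ground state. As in \cite{HK}, well-posedness comprises existence, uniqueness in a suitable subspace, and locally Lipschitz dependence on the data on compact time intervals. Let $S=-\partial_{x_1}\Delta$. A global solution \emph{scatters} in a Sobolev space if $e^{-tS}u(t)$ converges in that space as $t\to\pm\infty$.

In dimension six, the ground state is $W(x)=(1+|x|^2/24)^{-2}$. It satisfies $\Delta W+W^2=0$. Our main result is the following.

\begin{thm}\label{thm:d6}
For $d=6$, the Cauchy problem \eqref{eq:ZK} is globally well-posed for all $u_0\in\dot H^1(\R^6)$ with
\[
E(u_0)\le E(W),\qquad \|\nabla u_0\|_{L^2}\le\|\nabla W\|_{L^2}.
\]
If moreover $E(u_0)<E(W)$, then $\|u\|_{L^{9/2}(\R\times\R^6)}$ is bounded in terms of $E(u_0)$, and $u$ scatters in $\dot H^1$. In this case $u$ also scatters in $H^s$, provided that $u_0\in H^s$ and $s\ge1$.
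\end{thm}

Neither condition for scattering can be relaxed. The function $W$ is a stationary solution. If $E(u_0)<E(W)$ and $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$, then the solution scatters in neither time direction, see the end of Section \ref{sec:vir}. So the theorem identifies all scattering solutions of energy less than $E(W)$.

In dimension four, the ground state is the positive radial solution $\Phi\in H^1(\R^4)$ of $\Delta\Phi-\Phi+\Phi^2=0$.

\begin{thm}\label{thm:d4}
For $d=4$ and every $s>0$, the Cauchy problem \eqref{eq:ZK} is globally well-posed for all $u_0\in H^s_{\rm rad}(\R^4)$ with $\|u_0\|_{L^2}<\|\Phi\|_{L^2}$.
\end{thm}

The full analogue of Theorem \ref{thm:d6} would be scattering for all $u_0\in L^2(\R^4)$ below this mass. Theorem \ref{thm:d4} falls short of it: it misses $s=0$, it needs symmetry, and it does not give scattering. For the mass-critical generalized KdV equation, the corresponding statement is proved in the recent preprints \cite{ZLL,gKdV} by means of a one-dimensional monotonicity formula. We know of no counterpart of that formula for \eqref{eq:ZK}.

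The proof of Theorem \ref{thm:d6} follows the scheme of Kenig and Merle \cite{KM}, which builds on Bourgain's induction on energy \cite{Bo}. The finite mass of a minimal counterexample is obtained by the method of Killip and Visan \cite{KV}, which uses the double Duhamel formula of \cite{CKSTT2}. We then apply a virial identity in the transverse variables, in the spirit of the one known for Kadomtsev--Petviashvili equations \cite{Sa}. There are two obstacles. The virial functional contains $\partial_{x_1}^{-1}$, and the solution may drift in $x'$, with no Galilean boost in $x'$ to stop it. The main point is that the drift is almost straight on suitable long intervals, and that the four directions orthogonal to the drift and to $x_1$ give a positive virial up to exactly the energy $E(W)$. The operator $\partial_{x_1}^{-1}$ causes a logarithmic divergence, which we remove by a weighted estimate. Theorem \ref{thm:d4} combines an almost conserved energy, as in \cite{CKSTT1}, with long time Strichartz estimates. Dodson \cite{Do} used this combination for Schr\"odinger equations.

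In Section \ref{sec:loc} we extend the local theory of \cite{HK} to large data. A minimal counterexample to Theorem \ref{thm:d6} is constructed in Section \ref{sec:min}, analyzed in Section \ref{sec:dec}, and excluded in Section \ref{sec:vir}. In these sections $d=6$. Section \ref{sec:d4} contains the proof of Theorem \ref{thm:d4} and is independent of them.

\subsection{Notation}
We write $\partial_1=\partial_{x_1}$, and $\|\cdot\|_p$ and $\LR{\cdot,\cdot}$ for the norm of $L^p(\R^d)$ and the inner product of $L^2(\R^d)$. The symbol of $S$ is $i\varphi$, where $\varphi(\xi)=\xi_1|\xi|^2$. Fix $0\le\psi\in C_c^\infty((1/2,2))$ with $\sum_{N\in2^\Z}\psi(r/N)=1$ for $r>0$. For $N,\la,M\in2^\Z$, the multipliers $P_N$, $Q_\la$, $R_M$ have the symbols $\psi(|\xi|/N)$, $\psi(|\xi_1|/\la)$, $\psi(|\xi'|/M)$. We set $P_{\le a}=\sum_{N\le a}P_N$, etc., and
\[
\widetilde Q_\la=Q_{\la/2}+Q_\la+Q_{2\la},\qquad u_N=P_Nu,\qquad u_{N,\la}=P_NQ_\la u .
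\]
The largest and smallest of $N_1,N_2,N_3$ are $N_{\max}$ and $N_{\min}$, and likewise for $\la_j$. In any dimension, $\chi$ is a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$.

For an interval $I$, let $V^2_S(I)$ be the space of right-continuous $v:I\to L^2$ with
\[
\|v\|_{V^2_S}=\sup_t\|v(t)\|_2+\sup_{t_0<\dots<t_k}\Big(\sum_j\|e^{-t_jS}v(t_j)-e^{-t_{j-1}S}v(t_{j-1})\|_2^2\Big)^{\frac12}<\infty .
\]
Strichartz estimates for free solutions with time exponent $q>2$ extend to $V^2_S$ by \cite[Lemma 6.4]{KT}. Given an initial time $t_0\in I$, let $\mathcal IF(t)=\int_{t_0}^te^{(t-t')S}F(t')\,dt'$. Testing with piecewise free solutions gives, for $F\in L^1_{\rm loc}(I;L^2)$,
\begin{equation}\label{eq:dual}
\|\mathcal IF\|_{V^2_S}\lesssim\sup\Big|\int_I\LR{F,w}\,dt\Big|,
\end{equation}
where $w$ has compact support in time and $\|w\|_{V^2_S}\le1$. If $F$ is radial in $x'$, then $w$ may be taken radial in $x'$.

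\section{Bilinear estimates and the local theory for large data}\label{sec:loc}

We take two estimates from \cite{HK}. By \cite[Theorem 2.1]{HK},
\[
\|Q_\la e^{tS}f\|_{L^q_tL^r_{x'}L^2_{x_1}}\lesssim\la^{-1/q}\|f\|_2\qquad\text{if }q\ge2,\quad\tfrac2q=5\big(\tfrac12-\tfrac1r\big).
\]
With Bernstein's inequality in $x'$, this yields
\begin{equation}\label{eq:str}
\|v_{N,\la}\|_{L^p_{t,x'}L^2_{x_1}}\lesssim\la^{-\frac1p}N^{\frac52-\frac7p}\|v_N\|_{V^2_S},\qquad p\ge\tfrac{14}5 .
\end{equation}
The first estimate in the proof of \cite[Proposition 3.4]{HK} states that, for some $\e_0>0$,
\begin{equation}\label{eq:tri}
\Big|\iint u_{N_1}v_{N_2}\partial_1w_{N_3}\,dxdt\Big|\lesssim N_{\min}\Big(\frac{N_{\min}}{N_{\max}}\Big)^{\e_0}\|u_{N_1}\|_{V^2_S}\|v_{N_2}\|_{V^2_S}\|w_{N_3}\|_{V^2_S}.
\end{equation}

A \emph{weight} is a non-decreasing $\omega:2^\Z\to(0,\infty)$ with $\omega(2N)\le C_\omega\omega(N)$. Let $Y_\omega(I)$ be the space of all $u=\sum u_N$ with $u_N\in C(I;L^2)$ and
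\[
\|u\|_{Y_\omega(I)}^2=\sum_N\omega(N)^2\|u_N\|_{V^2_S(I)}^2<\infty .
\]
For $\omega(N)=N$ we write $Y(I)$. If $u\in Y(I)$, then $e^{-tS}u(t)$ is continuous in $\dot H^1$ and has limits at the ends of $I$. We also put
\[
\|u\|_{Z(I)}=\|u\|_{L^{9/2}(I\times\R^6)},\qquad\|u\|_{*,I}=\sup_NN^{-2}\|u_N\|_{L^\infty(I\times\R^6)} .
\]
By \eqref{eq:str} and Bernstein's inequality, $\|u_{N,\la}\|_Z\lesssim(\la/N)^{1/18}N\|u_N\|_{V^2_S}$. Hence $\|u\|_Z\lesssim\|u\|_Y$ by the Littlewood--Paley inequality.

Let $B(u,v)=-\mathcal I\partial_1(uv)$. A \emph{solution} is a function which belongs to $Y$ on compact subintervals of its domain and satisfies $u=e^{(t-t_0)S}u(t_0)+B(u,u)$.

\begin{lem}\label{lem:bil}
For every $\eta>0$ there is $C_\eta$, independent of $I$ and $t_0$, such that
\begin{align}
\|B(u,v)\|_{Y(I)}&\le\big(\eta\|u\|_{Y(I)}+C_\eta\min\{\|u\|_{Z(I)},\|u\|_{*,I}\}\big)\|v\|_{Y(I)},\label{eq:b1}\\
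\|B(u,u)\|_{Y_\omega(I)}&\le\big(\eta\|u\|_{Y(I)}+C_\eta\|u\|_{Z(I)}\big)\|u\|_{Y_\omega(I)} .\label{eq:b2}
\end{align}
In \eqref{eq:b2}, $C_\eta$ also depends on $C_\omega$. Moreover, if $u\in Y(I)$, if $v_n$ is bounded in $Y(I)$, and if $v_n(t)\rightharpoonup0$ in $\dot H^1$ for all $t$, then $B(u,v_n)\to0$ in $Y(I)$.
\end{lem}

\begin{proof}
We decompose $B(u,v)$ into the terms $P_{N_3}B(u_{N_1},v_{N_2})$ and use \eqref{eq:dual}. Let $\delta,\delta'>0$.

First, let $N_{\min}<\delta N_{\max}$, and by symmetry $N_1\le N_2$. Then $N_3\lesssim N_2$, and \eqref{eq:tri} gives
\[
\omega(N_3)\|P_{N_3}B(u_{N_1},v_{N_2})\|_{V^2_S}\lesssim\Big(\delta\frac{N_1N_3}{N_2^2}\Big)^{\frac{\e_0}3}N_1\|u_{N_1}\|_{V^2_S}\,\omega(N_2)\|v_{N_2}\|_{V^2_S}.
\]
We sum in $N_1$ and apply Schur's test. For small $\delta$, these terms obey \eqref{eq:b1} and \eqref{eq:b2} with the bracket replaced by $\frac\eta3\|u\|_Y$.

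In the other terms we insert projections $Q_{\la_j}$. The two largest $\la_j$ are comparable. By Bernstein's inequality in $x_1$ and \eqref{eq:str} with $p=3$,
\[
\Big|\iint u_{N_1,\la_1}v_{N_2,\la_2}\partial_1w_{N_3,\la_3}\Big|\lesssim\la_{\min}^{\frac16}\la_{\max}^{\frac13}N_{\max}^{\frac12}\|u_{N_1}\|_{V^2_S}\|v_{N_2}\|_{V^2_S}\|w_{N_3}\|_{V^2_S}.
\]
So the terms with $\la_{\min}<\delta'N_{\max}$ obey the same bound, if $\delta'$ is small in terms of $\delta$ and $\eta$.

For each $N_3$ there remain $O_\eta(1)$ terms, in which all six frequencies are comparable. Here $\|w_{N_3,\la_3}\|_{L^3_{t,x}}\lesssim_\eta\|w_{N_3}\|_{V^2_S}$, and likewise for $u$ and $v$. Hence the $V^2_S$ norm of such a term is at most
\begin{equation}\label{eq:b3}
C_\eta N_1\|u_{N_1,\la_1}v_{N_2,\la_2}\|_{L^{3/2}_{t,x}}\lesssim_\eta N_1\|u_{N_1,\la_1}\|_{L^3_{t,x}}\|v_{N_2}\|_{V^2_S}.
\end{equation}
We rescale to $N_1=1$ and interpolate $L^3$ between $L^{14/5}$ and either $L^{9/2}$ or $L^\infty$. This shows that, for any $\eta'>0$,
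\[
N_1\|u_{N_1,\la_1}\|_{L^3_{t,x}}\le\eta'\|u\|_Y+C_{\eta,\eta'}\min\{\|u\|_Z,\|u\|_*\},
\]
and \eqref{eq:b1}, \eqref{eq:b2} follow.

For the last claim, note that $P_{N_2}Q_{\la_2}v_n$ tends to zero pointwise and is bounded in $L^3_{t,x}\cap L^\infty_{t,x}$. Approximating $u_{N_1,\la_1}$ in $L^3_{t,x}$ by test functions, we see that the left side of \eqref{eq:b3} tends to zero. We sum by dominated convergence, with the $\ell^2$ majorant $CN_1\|u_{N_1}\|_{V^2_S}$, and then let $\eta\to0$.
\end{proof}

\begin{prop}\label{prop:loc}
Let $A>0$ and $f\in\dot H^1$.
\begin{enumerate}
\item[(i)] Let $\|\tilde u\|_{Y(I)}\le A$ and $\mathcal E=\tilde u-e^{(t-t_0)S}f-B(\tilde u,\tilde u)$. If $\|\mathcal E\|_{Y(I)}$ is small in terms of $A$, there is a solution with $u(t_0)=f$ and $\|u-\tilde u\|_{Y(I)}\lesssim_A\|\mathcal E\|_{Y(I)}$.
\item[(ii)] There is a unique maximal solution on an interval $(T_-,T_+)$ with $u(0)=f$. If $u\in Y([0,T_+))$, then $T_+=\infty$ and $u$ scatters as $t\to\infty$.
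\item[(iii)] Let $u$ be a solution with $\sup_I\|\nabla u\|_2\le A$. Then $\|u\|_{Y(I)}$ is bounded in terms of $A$ and $\|u\|_{Z(I)}$. There is $\delta_*(A)>0$ such that $\|u\|_{*,I}\le\delta_*$ implies $\|u\|_{Y(I)}\lesssim A$.
\item[(iv)] If a solution belongs to $Y(I)$ and $u(t_0)\in\dot H^s$, $s\ge0$, then $u\in Y_\omega(I)$ for $\omega(N)=N^s$. The energy is conserved, and so is the mass if it is finite at some time.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Split $I$ into $O_A(1)$ intervals on which $\|\tilde u\|_Z$ is small. On each of them $2B(\tilde u,\cdot)$ has norm at most $\frac12$, by \eqref{eq:b1}. Solving on one interval after the other, we see that $1-2B(\tilde u,\cdot)$ has an inverse on $Y(I)$ of norm $O_A(1)$. The equation for $v=u-\tilde u$ is $v-2B(\tilde u,v)=B(v,v)-\mathcal E$, and it is solved by contraction.

(ii) For existence, apply (i) and \eqref{eq:b1} to $\tilde u=e^{tS}f$ on a short interval. Two solutions with the same data satisfy $u-u'=B(u+u',u-u')$, so they coincide by the invertibility just proved. If $u\in Y([0,T_+))$, then $e^{-tS}u(t)$ converges as $t\to T_+$, which gives the last claim.

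(iii) For $t_0\in I$, the function $y(t)=\|u\|_{Y([t_0,t])}$ is continuous, by dominated convergence and because each $e^{-tS}u_N$ is Lipschitz in $L^2$. By \eqref{eq:b1},
\[
y\le CA+\eta y^2+C_\eta\min\{\|u\|_Z,\|u\|_*\}\,y .
\]
Thus $y\le2CA$ as long as the minimum is small in terms of $A$. Both claims follow, the first after subdividing $I$.

(iv) Let $\omega(N)=\min\{N^s,LN\}$. Then $u\in Y_\omega(I)$, and $C_\omega$ is independent of $L$. We apply \eqref{eq:b2} on intervals where $\|u\|_Z$ is small and let $L\to\infty$. In particular, data in $H^\infty$ give solutions in $H^\infty$, which conserve mass and energy. By (i) and approximation, every solution conserves the energy and satisfies $\|u(t)\|_2\le\|u(t')\|_2$ for all $t,t'$.
\end{proof}

\section{Variational estimates and minimal solutions}\label{sec:min}

Let $\kappa=\|\nabla W\|_2^2$, so that $E(W)=\kappa/6$. The sharp Sobolev inequality \cite{Au,Ta} reads
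\begin{equation}\label{eq:sob}
\|f\|_3^3\le\kappa^{-\frac12}\|\nabla f\|_2^3 .
\end{equation}
We write $y=(x_3,\dots,x_6)$ and define
\[
\cA=\{f\in\dot H^1:E(f)\le\kappa/6,\ \|\nabla f\|_2^2\le\kappa\},\qquad K(f)=\|\nabla_yf\|_2^2-\frac23\int f^3\,dx .
\]

\begin{lem}\label{lem:var}
If $\|\nabla f\|_2^2\le\kappa$, then $\|\nabla f\|_2^2\le6E(f)$. The set $\cA$ is invariant under the flow. If $f\in\cA$ and $E(f)<E(W)$, then
\begin{equation}\label{eq:K}
K(f)\ge\Big(1-\sqrt{E(f)/E(W)}\Big)\|\nabla_yf\|_2^2 .
\end{equation}
\end{lem}

\begin{proof}
If $\|\nabla f\|_2^2\le\kappa$, then $\|f\|_3^3\le\|\nabla f\|_2^2$. This gives the first claim, and shows that $\theta\mapsto E(\theta f)$ is strictly increasing on $[0,1]$ for $f\ne0$. A solution with energy below $\kappa/6$ therefore never has $\|\nabla u\|_2^2=\kappa$, and it stays in $\cA$ if it starts there. For energy $\kappa/6$, we approximate $u_0$ by $\theta u_0$.

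Let $X(f)=\|\partial_1f\|_2^2+\|\partial_2f\|_2^2$. We apply \eqref{eq:sob} to $f(\nu^2x_1,\nu^2x_2,y/\nu)$ and optimize in $\nu>0$. The result is
\[
\tfrac23\|f\|_3^3\le\sqrt{3X(f)/\kappa}\;\|\nabla_yf\|_2^2 .
\]
Thus $K\ge0$ whenever $X\le\kappa/3$. Since $2E=X+K$, the equality $X(\theta f)=\kappa/3$ for some $\theta\in[0,1]$ would imply $E(f)\ge E(\theta f)\ge\kappa/6$. Hence $X(f)<\kappa/3$. Then $K(f)\ge0$ and $X(f)\le2E(f)$, and \eqref{eq:K} follows.
\end{proof}

Let $E_c$ be the supremum of all $E_0\le E(W)$ such that the solutions with data in $\cA$ and energy at most $E_0$ are global and form a bounded subset of $Y(\R)$. Our goal is $E_c=E(W)$.

Let $G$ be the group of the maps $f\mapsto N^2f(N(\cdot-a))$ with $N\in2^\Z$, $a\in\R^6$. Put $\delta_*=\delta_*(\sqrt\kappa)$. We call $f$ \emph{normalized} if $|P_1f(0)|\ge\delta_*$. By Proposition \ref{prop:loc}(iii), every solution in $\cA$ whose $Y(I)$ norm is sufficiently large, or infinite, satisfies
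\begin{equation}\label{eq:bub}
|P_1(gu(t))(0)|>\delta_*\qquad\text{for some }t\in I,\ g\in G .
\end{equation}

\begin{lem}\label{lem:ps}
Let $f_n\in\cA$ be normalized, with $\limsup E(f_n)\le E_c$. Suppose that the $Y$ norms of the maximal solutions, which may be infinite, tend to $\infty$. Then a subsequence of $f_n$ converges in $\dot H^1$.
\end{lem}

\begin{proof}
We may assume $f_n\rightharpoonup f$, and $f\ne0$ by normalization. Let $r_n=f_n-f$. Then $r_n\rightharpoonup0$ in $L^3$, and $r_n^2\rightharpoonup0$ in $L^{3/2}$ by Rellich's theorem. Therefore
\[
\|\nabla f_n\|_2^2=\|\nabla f\|_2^2+\|\nabla r_n\|_2^2+o(1),\qquad E(f_n)=E(f)+E(r_n)+o(1).
\]
Suppose $\liminf\|\nabla r_n\|_2>0$. By Lemma \ref{lem:var}, there is $c>0$ such that, for large $n$, both $f$ and $r_n$ lie in $\cA$ and have energy at most $E_c-c$. So the corresponding solutions $v$ and $v_n$ are bounded in $Y(\R)$.

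The sequence $v_n$ is bounded in $L^\infty\dot H^1$, and $\partial_tv_n$ is bounded in $L^\infty H^{-2}$. Along a subsequence, $v_n(t)\rightharpoonup v_\infty(t)$ in $\dot H^1$ for all $t$, and then $v_n(t)^2\rightharpoonup v_\infty(t)^2$ in $L^{3/2}$. Hence $v_\infty=B(v_\infty,v_\infty)$, and $v_\infty\in Y(\R)$ by lower semicontinuity. Uniqueness gives $v_\infty=0$. By Lemma \ref{lem:bil}, $B(v,v_n)\to0$ in $Y(\R)$. Proposition \ref{prop:loc}(i) with $\tilde u=v+v_n$ now shows that the solutions with data $f_n$ are bounded in $Y(\R)$ along the subsequence, a contradiction.
\end{proof}

Let $\cC$ be the set of all $f\in\cA$ with $E(f)\le E_c$ whose solution does not belong to $Y([0,T_+))$. It is invariant under $G$ and under the flow, it does not contain $0$, and it is closed by Proposition \ref{prop:loc}(i).

\begin{lem}\label{lem:glob}
There is a compact set $\cK\subset\cC$ such that every solution with data in $\cC$ lies in $G\cK$ for $t$ close to $T_+$. All solutions with data in $\cA$ and energy at most $E_c$ are global.
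\end{lem}

\begin{proof}
The set $\cK_0$ of normalized elements of $\cC$ is compact by Lemma \ref{lem:ps}. Let $f\in\cK_0$ have the solution $u$. By Proposition \ref{prop:loc}(iii) and \eqref{eq:bub}, there are $t_f\in(0,T_+)$ and $g_f\in G$ with
\[
\|u\|_{Z([0,t_f])}>1,\qquad|P_1(g_fu(t_f))(0)|>\delta_* .
\]
These inequalities persist for data in a closed neighborhood $\mathcal U_f$ of $f$ in $\cK_0$. Cover $\cK_0$ by finitely many $\mathcal U_f$, and let $\cK$ be the union of the corresponding compact sets $\{u(t):u(0)\in\mathcal U_f,\ 0\le t\le t_f\}$. A solution with data in $\cC$ meets $G\cK_0$ at some time $t_0$, by \eqref{eq:bub}. Inductively we find $t_0<t_1<\dots$ with $u(t_j)\in G\cK_0$, $u([t_j,t_{j+1}])\subset G\cK$ and $\|u\|_{Z([t_j,t_{j+1}])}>1$. The last property forces $t_j\to T_+$. Thus, for $t\ge t_0$,
\begin{equation}\label{eq:ap}
u(t,x)=N(t)^2\phi_t\big(N(t)(x-a(t))\big),\qquad\phi_t\in\cK .
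\end{equation}

Suppose $T_+<\infty$. Lifespans are bounded from below on $\cK$, so $N(t)\to\infty$, and $u_N(t)\to0$ in $L^2$ as $t\to T_+$ for each $N$. Since $\|P_N\partial_1u^2\|_2\lesssim N^2\|u\,\partial_1u\|_{6/5}\lesssim N^2$, Duhamel's formula gives
\[
\|u_N(t)\|_2\lesssim\min\{N^2(T_+-t),N^{-1}\},\qquad\text{so}\qquad\|u(t)\|_2\lesssim(T_+-t)^{\frac13}.
\]
By conservation of mass $u=0$, which is false. Hence $T_+=\infty$ for data in $\cC$. For the other data in question this holds by Proposition \ref{prop:loc}(ii). Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$.
\end{proof}

\begin{prop}\label{prop:min}
If $E_c<E(W)$, there is a global solution which satisfies \eqref{eq:ap} for all $t\in\R$, with $N(t)\ge1$. For every $k>0$,
\begin{equation}\label{eq:lc}
|t-t'|\le kN(t)^{-3}\quad\Longrightarrow\quad N(t')\sim_kN(t),\quad|a(t')-a(t)|\lesssim_kN(t)^{-1}.
\end{equation}
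\end{prop}

\begin{proof}
There are solutions in $\cA$ with energy at most $E_c+\frac1n$ and $Y$ norm at least $n$. By \eqref{eq:bub} we may take their data normalized. Lemma \ref{lem:ps} provides a limit, whose solution is not in $Y(\R)$ by Proposition \ref{prop:loc}(i). Reversing time if necessary, we find that $\cC\ne\emptyset$. So there is a solution $u$ which satisfies \eqref{eq:ap} for $t\ge0$.

If $\phi_n\in\cK$ and $g_n\in G$ leaves every compact set, then $g_n\phi_n\rightharpoonup0$. Hence $G\cK$ is closed, and the parameters $N,N^{-1},a$ are bounded on each compact subset of $G\cK$. By Lemma \ref{lem:glob}, the flow maps $[-k,k]\times\cK$ to a compact set. This proves \eqref{eq:lc} for every solution and all times $t,t'$ at which \eqref{eq:ap} holds.

Taking $t'=0$ in \eqref{eq:lc}, we see that $tN(t)^3\to\infty$ as $t\to\infty$. Consequently, a limit point of $\phi_t$ as $t\to\infty$ generates a solution which lies in $G\cK$ for all $t\in\R$. We call it $u$ again.

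For each $k$ there is a time $s_k$ with $N(t)\ge N(s_k)$ for $|t-s_k|\le kN(s_k)^{-3}$. Otherwise we could choose $t_0,t_1,\dots$ with $N(t_{j+1})\le N(t_j)/2$ and $|t_{j+1}-t_j|\le kN(t_j)^{-3}$. Then $|t_j-t_0|\le kN(t_j)^{-3}$ and $N(t_j)\to0$, contrary to \eqref{eq:lc}. A limit point of $\phi_{s_k}$ as $k\to\infty$ generates the required solution.
\end{proof}

\section{Dispersive estimates and the decay of minimal solutions}\label{sec:dec}

In this section, $u$ is the solution from Proposition \ref{prop:min}, $F=u^2$, and constants may depend on $u$.

For fixed $\xi_1$, the group $e^{tS}$ is, up to a phase, the Schr\"odinger group $e^{-it\xi_1\Delta_{x'}}$ on $\R^5$. This observation also underlies the Strichartz estimates of \cite{HK}. The dispersive estimate, Plancherel's theorem in $x_1$, and the inequalities of Minkowski and Bernstein give, for $2\le r\le\infty$,
\begin{equation}\label{eq:disp}
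\|e^{tS}f_{N,\la}\|_{L^r_{x'}L^2_{x_1}}\lesssim(N^{-2}+\la|t|)^{-\frac52(1-\frac2r)}\|f_{N,\la}\|_{L^{r'}_{x'}L^2_{x_1}} .
\end{equation}

For each $N$, the family $u_N(t,\cdot+a(t))$ is precompact in $L^2$. If $\widehat g$ is smooth and compactly supported in $\{\xi_1\ne0\}$, then $\|e^{tS}g\|_\infty\to0$ by \eqref{eq:disp}. Thus $e^{-tS}u(t)\rightharpoonup0$ as $t\to\pm\infty$, and, for both signs,
\begin{equation}\label{eq:duh}
u(t)=\int_t^{\pm\infty}e^{(t-t')S}\partial_1F(t')\,dt'
\end{equation}
as a weak limit in $\dot H^1$. We shall pair the forward formula with the backward one, and use
\begin{equation}\label{eq:int}
\iint_{t''<t<t'}(b+|t'-t''|)^{-\sigma}\,dt'dt''\sim b^{2-\sigma}\qquad(\sigma>2).
\end{equation}

\begin{lem}\label{lem:mass}
The family $u(t,\cdot+a(t))$, $t\in\R$, is precompact in $H^1$, and $|a(t)-a(t')|\lesssim1+|t-t'|$.
\end{lem}

\begin{proof}
We adapt \cite[Section 6]{KV} to mixed norms. Put
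\[
b_N=\sup_t\|u_N(t)\|_2,\qquad A_N=N^{-\frac12}\sup_t\|u_N(t)\|_4 .
\]
Then $A_N\lesssim Nb_N\lesssim1$. Since $N(t)\ge1$, we have $Nb_N\to0$ as $N\to0$.

By \eqref{eq:duh}, \eqref{eq:disp} with $r=4$, and Bernstein's inequality in $x_1$,
\[
\|u_{N,\la}(t)\|_4\lesssim(\la N)^{\frac12}\|P_NF\|_{L^\infty_tL^{4/3}_x}.
\]
We sum over $\la\lesssim N$ and apply H\"older's inequality to obtain
\[
A_N\lesssim\sum_{N_2\ge N/8}b_{N_2}\sum_{N_1\le N_2}(NN_1)^{\frac12}A_{N_1}.
\]
Given $\eta>0$, choose $N_0\le1$ with $N_2b_{N_2}\le\eta$ for $N_2\le N_0$. Splitting the sum at $N_0$, we get
\[
A_N\le C_\eta N^{\frac12}+C\eta\sum_{N_1\le1}\min\Big\{\frac N{N_1},\frac{N_1}N\Big\}^{\frac12}A_{N_1}.
\]
For small $\eta$, this bounds $\sup_{N\le1}A_N/(N^{7/16}+\sigma)$ uniformly in $\sigma>0$. So $\|u_N\|_4\lesssim N^{15/16}$ for $N\le1$, and for these $N$
\[
\|u_N\|_{L^{12/5}_{x'}L^{24}_{x_1}}\lesssim N^{\frac38}\|u_N\|_2^{\frac23}\|u_N\|_4^{\frac13}\lesssim N^{\frac1{48}}.
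\]
For $N\ge1$, the same norm is $O(N^{-1/8})$ by Bernstein's inequality. These bounds are summable. Therefore
\[
\|P_NQ_\la F\|_{L^{12/11}_{x'}L^2_{x_1}}\lesssim\la^{\frac1{24}}\|P_NF\|_{L^{12/11}_{x'}L^{24/13}_{x_1}}\lesssim\la^{\frac1{24}}\sum_{M\ge N/8}b_M .
\]
For $r=12$, the decay rate in \eqref{eq:disp} is $\frac{25}{12}>2$. Pairing the two formulas \eqref{eq:duh} and using \eqref{eq:int}, we find
\[
\|u_{N,\la}(t)\|_2^2\lesssim N^{\frac16}\|P_NQ_\la F\|_{L^\infty_tL^{12/11}_{x'}L^2_{x_1}}^2,\qquad\text{hence}\qquad b_N\lesssim N^{\frac18}\sum_{M\ge N/8}b_M .
\]
Starting from $b_N\lesssim N^{-1}$, finitely many iterations give $b_N\lesssim N^{1/8}$. In particular $\sum_Nb_N<\infty$.

If $N(t_n)\to\infty$, then $\|u_N(t_n)\|_2\to0$ for each $N$, and so $\|u(t_n)\|_2\to0$. This contradicts the conservation of mass. Thus $N(t)\sim1$. The claims follow from \eqref{eq:ap}, the summability of $b_N$, and \eqref{eq:lc}.
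\end{proof}

\begin{lem}\label{lem:reg}
We have $u\in L^\infty(\R;H^k)$ for every $k$.
\end{lem}

\begin{proof}
Let $\gamma_N=\sup_t\|u_N\|_{V^2_S([t,t+1])}$ and $\Gamma_N=\sum_{M\ge N/8}\gamma_M$. By Lemma \ref{lem:mass} and Proposition \ref{prop:loc}(i), the restrictions of $u$ to unit intervals are precompact in $Y([0,1])$, up to translations. So $N\gamma_N$ is bounded and tends to $0$ as $N\to\infty$. On every unit interval, \eqref{eq:tri} now gives
\begin{equation}\label{eq:near}
\|P_NB(u,u)\|_{V^2_S}\lesssim\sum_{N_2\ge N/8}\gamma_{N_2}\sum_{N_1\le N_2}\Big(\frac{N_1}{N_2}\Big)^{\e_0}N_1\gamma_{N_1}\le\eta_N\Gamma_N,
\end{equation}
where $\eta_N\to0$ as $N\to\infty$.

Let $\tau\ge1$. In \eqref{eq:duh}, write $u_N(t)=n_\pm+f_\pm$, where $n_\pm$ is the integral over $|t'-t|\le\tau$. Then $\|n_\pm\|_2\lesssim\tau\eta_N\Gamma_N$ by \eqref{eq:near}. Since $H^1\subset L^2_{x'}L^\infty_{x_1}$, we have $\|P_NQ_\la F\|_{L^1_{x'}L^2_{x_1}}\lesssim\min\{\la,1\}^{1/2}\Gamma_N$. Hence \eqref{eq:disp} with $r=\infty$ yields
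\[
|\LR{f_+,f_-}|\le\sum_\la|\LR{Q_\la f_+,\widetilde Q_\la f_-}|\lesssim\sum_\la(\la\tau)^{-\frac12}\min\{\la,1\}\Gamma_N^2\lesssim\tau^{-\frac12}\Gamma_N^2 .
\]
Expanding $\LR{u_N-n_+,u_N-n_-}$ shows that
\[
\|u_N(t)\|_2^2\lesssim\|n_+\|_2^2+\|n_-\|_2^2+|\LR{f_+,f_-}| .
\]
Together with \eqref{eq:near}, this gives $\gamma_N\lesssim(\tau\eta_N+\tau^{-1/4})\Gamma_N$. Since $\tau$ is arbitrary, $\gamma_N=o(\Gamma_N)$ as $N\to\infty$.

For $k,L\ge1$, let $\omega(N)=\min\{N^k,LN\}$ and $\beta=\sup_{N\ge1}\omega(N)\gamma_N<\infty$. For $N\ge8$ we have $\omega(N)\Gamma_N\lesssim_k\beta$. Thus $\beta\le C_k+\beta/2$ with $C_k$ independent of $L$. We let $L\to\infty$.
\end{proof}

The next lemma controls the operator $\partial_1^{-1}$. We write $a=(a_1,a')$ and
\[
\la_*=\min\{\la,1\},\qquad m_\la=\min\{\la,\la^{-1}\}.
\]

\begin{lem}\label{lem:low}
For all $t\in\R$, $\la\in2^\Z$, $k\ge0$ and $r>0$,
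\begin{align}
\|Q_\la u(t)\|_{H^k}^2&\lesssim_km_\la,\label{eq:l1}\\
\int_{|x'-a'(t)|\ge r}|Q_\la u(t)|^2\,dx&\lesssim m_\la(\la_*r)^{-\frac18}.\label{eq:l2}
\end{align}
\end{lem}

\begin{proof}
All constants below are uniform in time, so we may take $t=0$ and $a(0)=0$. Bernstein's inequality and the bound $|\widehat f(\xi)|\lesssim(1+|\xi|)^{-5}\|f\|_{W^{5,1}}$ imply
\begin{equation}\label{eq:w1}
\|Q_\la f\|_{L^1_{x'}L^2_{x_1}}+\|Q_\la f\|_{H^1}\lesssim m_\la^{\frac12}\|f\|_{W^{5,1}} .
\end{equation}
Let $h=h(x')$ be the Fourier transform of a measure of total variation $O(1)$. We claim that
\begin{equation}\label{eq:w2}
|\LR{he^{-t'S}Q_\la\partial_1f,e^{-t''S}Q_\la\partial_1g}|\lesssim\frac{\la^2m_\la\|f\|_{W^{5,1}}\|g\|_{W^{5,1}}}{(1+\la|t'-t''|)^{5/2}} .
\end{equation}
It suffices to consider $h=e^{i\zeta\cdot x'}$. For fixed $\xi_1$, the operator $e^{t''S}he^{-t'S}$ is then the composition of $e^{(t''-t')S}$, a translation in $x'$ and a unimodular factor. So it is unitary on $L^2(\R^5)$, and its kernel is $O(|\xi_1(t'-t'')|^{-5/2})$. Now \eqref{eq:w2} follows from \eqref{eq:w1}.

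By Lemma \ref{lem:reg}, all spatial derivatives of $F$ lie in $L^\infty_tL^1_x$. Thus \eqref{eq:duh}, \eqref{eq:int} and \eqref{eq:w2} with $h=1$, applied to $u$ and its derivatives, give \eqref{eq:l1}.

Let $\phi_r=1-\chi(x'/r)$ and $\mu(r)=\sup_t\int_{|x'-a'(t)|\ge r}u^2\,dx$. By Lemma \ref{lem:mass}, $\mu(r)\to0$ as $r\to\infty$. We show that
\begin{equation}\label{eq:w3}
\|\phi_rQ_\la u(0)\|_2^2\lesssim m_\la\big(\mu(r/8)^{\frac32}+(\la_*r)^{-\frac18}\big).
\end{equation}
In view of \eqref{eq:l1}, we may assume that $\tau=(\la_*r)^{1/4}$ is large. By \eqref{eq:duh}, the left side is at most
\[
\iint_{t''<0<t'}|\LR{\phi_re^{-t'S}Q_\la\partial_1F(t'),\phi_re^{-t''S}Q_\la\partial_1F(t'')}|\,dt'dt''.
\]
By \eqref{eq:w2} with $h=\phi_r^2$, the region $t'-t''\ge\tau/\la$ contributes $O(m_\la\tau^{-1/2})$.

In the remaining region, both times satisfy $|t|\le\tau/\la\le r\tau^{-3}$. Hence $|a(t)|\le r/8$ by Lemma \ref{lem:mass}. We split $F=F_{\rm out}+F_{\rm in}$, where $F_{\rm out}=(\phi_{r/4}u)^2$. Interpolation between $L^2$ and $H^{20}$ gives
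\[
\|F_{\rm out}(t)\|_{W^{5,1}}\lesssim\|\phi_{r/4}u(t)\|_{H^5}^2\lesssim\mu(r/8)^{\frac34}.
\]
By \eqref{eq:w2}, the term with two factors $F_{\rm out}$ contributes $O(m_\la\mu(r/8)^{3/2})$. On the other hand, $\phi_rQ_\la\partial_1F_{\rm in}=0$, and $\|[\phi_r,S]v\|_2\lesssim r^{-1}\|\partial_1v\|_{H^1}$. So Duhamel's formula and \eqref{eq:w1} yield
\[
\|\phi_re^{-tS}Q_\la\partial_1F_{\rm in}(t)\|_2\lesssim\frac{\la|t|}r\,\la m_\la^{\frac12}\le\frac\tau r\,\la m_\la^{\frac12}.
\]
The other factor has $L^2$ norm $O(\la m_\la^{1/2})$, and the region has area at most $(\tau/\la)^2$. Thus the terms containing $F_{\rm in}$ contribute $O(m_\la\tau^3/r)=O(m_\la\tau^{-1})$. This proves \eqref{eq:w3}.

Since $\phi_r$ commutes with $Q_\la$, we can sum \eqref{eq:w3} over $\la$ by orthogonality. This gives $\mu(2r)\lesssim\mu(r/8)^{3/2}+r^{-1/8}$. Hence $\mu(16r)\le\frac12\mu(r)+Cr^{-1/8}$ for large $r$, and so $\mu(r)\lesssim r^{-1/8}$. Inserting this into \eqref{eq:w3}, we obtain \eqref{eq:l2}.
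\end{proof}

\section{Virial estimates and the proof of Theorem \ref{thm:d6}}\label{sec:vir}

We first choose long intervals on which the drift is almost straight.

\begin{lem}\label{lem:flat}
Let $a':\R\to\R^5$ satisfy $|a'(t)-a'(t')|\lesssim1+|t-t'|$, and let $\delta>0$. For every sufficiently large $T$, there are $t_0$ and a line through $a'(t_0)$ and $a'(t_0+T)$ whose distance from $a'(t)$ is at most $\delta T$ for all $t\in[t_0,t_0+T]$.
\end{lem}

\begin{proof}
The function $D(T)=\sup_t|a'(t+T)-a'(t)|$ is subadditive and locally bounded. So $D(T)/T$ has a finite limit $v$, and $D(t)\le vt+o(T)$ uniformly for $0\le t\le T$. Choose $t_0$ with $|a'(t_0+T)-a'(t_0)|\ge D(T)-1$. For $t\in[t_0,t_0+T]$,
\[
|a'(t)-a'(t_0)|+|a'(t_0+T)-a'(t)|\le|a'(t_0+T)-a'(t_0)|+o(T).
\]
Thus $a'(t)$ lies in an ellipsoid with foci $a'(t_0)$ and $a'(t_0+T)$ whose minor axes have length $o(T)$.
\end{proof}

\begin{prop}\label{prop:Ec}
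We have $E_c=E(W)$.
\end{prop}

\begin{proof}
Suppose not, and let $u$ be the solution from Section \ref{sec:dec}. The function $(f,e)\mapsto\|e\cdot\nabla f\|_2$ is continuous and positive on $\cK\times\mathbb S^5$. By \eqref{eq:K}, there is $c>0$ such that $K(u(t))\ge4c$ for all $t$, and this remains true after any rotation in $x'$.

Let $\delta>0$, let $T$ be large, and apply Lemma \ref{lem:flat}. After translations and a rotation in $x'$, we may assume that $t_0=0$ and that the line is the $x_2$-axis. These changes preserve the equation and all constants. Put $\rho=2\delta T$. The $y$-component $a_y$ of $a$ then satisfies
\begin{equation}\label{eq:ay}
a_y(0)=a_y(T)=0,\qquad|a_y(t)|\le\rho/2\quad(0\le t\le T).
\end{equation}
For a small $\eta>0$, set $\nu=\eta/\rho$ and
\[
b(y)=y\chi(y/\rho),\qquad\Lambda=b\cdot\nabla_y+\tfrac12\dv b,\qquad V(t)=\tfrac12\LR{\partial_1^{-1}Q_{>\nu}u,\Lambda u}.
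\]
The operators $\Lambda$ and $\partial_1^{-1}Q_{>\nu}$ are skew-symmetric and commute. Hence, by Lemma \ref{lem:reg} and the equation,
\[
V'=-\LR{\Delta u+u^2,\Lambda u}+\LR{\Delta u+u^2,\Lambda Q_{\le\nu}u}.
\]
After integration by parts, the first term equals
\[
\int\sum_{j,k=3}^6\partial_jb_k\,\partial_ju\,\partial_ku-\frac14(\Delta\dv b)u^2-\frac16(\dv b)u^3\,dx .
\]
On $|y|\le\rho$ the integrand is that of $K(u)$. By \eqref{eq:ay} and Lemma \ref{lem:mass}, the first term is $K(u(t))+o(1)$ as $\rho\to\infty$, uniformly on $[0,T]$.

We turn to the second term. By \eqref{eq:l1} and Bernstein's inequality in $x_1$,
\[
\|Q_{\le\nu}u\|_{H^k}\lesssim_k\nu^{\frac12},\qquad\|Q_{\le\nu}u\|_{W^{1,\infty}}\lesssim\nu .
\]
The commutator $[\Delta,\Lambda]$ is of second order, with coefficients bounded uniformly in $\rho\ge1$. Therefore
\[
\LR{\Delta u,\Lambda Q_{\le\nu}u}=\tfrac12\LR{u,[\Delta,\Lambda]Q_{\le\nu}u}=O(\nu^{\frac12}),\qquad|\LR{u^2,\Lambda Q_{\le\nu}u}|\lesssim\rho\nu=\eta .
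\]
We fix $\eta$, independently of $\delta$ and $T$, so that the last term is at most $c$. Then $V'\ge c$ on $[0,T]$ if $\rho$ is large.

Finally, let $t\in\{0,T\}$. By \eqref{eq:ay}, $|b(y)|\lesssim\min\{|x'-a'(t)|,\rho\}$. Using \eqref{eq:l1}, and summing \eqref{eq:l2} over dyadic $r\le\rho$, we get
\[
\|(1+|b|)Q_\la u(t)\|_2\lesssim m_\la^{\frac12}\rho(\la_*\rho)^{-\frac1{16}}.
\]
Moreover, $\|\partial_1^{-1}\widetilde Q_\la u\|_{H^1}\lesssim\la^{-1}m_\la^{1/2}$ by \eqref{eq:l1}. Hence
\[
|V(t)|\le\sum_{\la>\nu}|\LR{\Lambda\partial_1^{-1}\widetilde Q_\la u,Q_\la u}|\lesssim\rho\sum_{\la>\nu}\frac{m_\la}\la(\la_*\rho)^{-\frac1{16}}\lesssim\eta^{-\frac1{16}}\rho .
\]
We conclude that $cT\le V(T)-V(0)\le C\eta^{-1/16}\delta T$ for all large $T$, where $C$ is independent of $\delta$. For small $\delta$ this is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:d6}]
By Proposition \ref{prop:Ec} and Lemma \ref{lem:glob}, all solutions with data in $\cA$ are global. Uniqueness and Lipschitz dependence are contained in Proposition \ref{prop:loc}. If $E(u_0)<E(W)=E_c$, then $\|u\|_{Y(\R)}$ is bounded in terms of $E(u_0)$. This gives the $L^{9/2}$ bound and scattering in $\dot H^1$. Scattering in $H^s$ follows from Proposition \ref{prop:loc}(iv), applied with the exponents $0$ and $s$.
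\end{proof}

We also justify the remark after Theorem \ref{thm:d6}. If $E(u_0)<\kappa/6$ and $\|\nabla u_0\|_2^2>\kappa$, then $\|\nabla u(t)\|_2^2>\kappa$ throughout the lifespan, by Lemma \ref{lem:var} and continuity. Scattering in one direction would give $\|u(t)\|_3\to0$, by \eqref{eq:disp} and density. Then $\|\nabla u(t)\|_2^2\to2E(u_0)<\kappa/3$, which is impossible.

\section{Long time estimates and the proof of Theorem \ref{thm:d4}}\label{sec:d4}

From now on $d=4$, and all functions are radial in $x'$. Space-time norms are taken over an interval $I$ of length at most $T$. Constants may depend on a parameter $0<\e<\frac18$.

\begin{lem}\label{lem:s4}
We have
\begin{align}
\|Q_\la R_{>M}v\|_{L^2_tL^4_{x'}L^2_{x_1}}&\lesssim(T\la M^2)^\e\la^{-\frac12}M^{-\frac14}\|v\|_{V^2_S},\label{eq:s1}\\
\|v_{N,\la}\|_{L^2_tL^4_{x'}L^m_{x_1}}&\lesssim(T\la N^2)^\e\la^{-\frac1m}N^{-\frac14}\|v_N\|_{V^2_S}.\label{eq:s2}
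\end{align}
Here $m\in\{4,\infty\}$, and $m=2$ is also allowed if $\la\le N/8$.
\end{lem}

\begin{proof}
Let $\frac1q=\frac12-\e$. The radial Strichartz estimate \cite[Theorem 4.1]{HK}, which rests on \cite{CL}, gives
\[
\|Q_\la R_Me^{tS}f\|_{L^q_tL^4_{x'}L^2_{x_1}}\lesssim\la^{-\frac1q}M^{\frac34-\frac2q}\|f\|_2 .
\]
We pass to $V^2_S$, use H\"older's inequality in $t$ and sum in $M$. This proves \eqref{eq:s1}. With Bernstein's inequality, it also proves \eqref{eq:s2} for $R_{>N/8}v$ and all $m\ge2$.

On the Fourier support of $R_{\le N/8}v_N$ we have $|\xi'|\le N/4$ and $|\xi_1|\ge\sqrt3N/4$. So this part occurs only if $N/8<\la\lesssim N$. On this set, $\det D^2\varphi=16\xi_1^2(3\xi_1^2-|\xi'|^2)\sim N^4$. For $N=1$, stationary phase gives the decay rate $|t|^{-2}$, and hence the Strichartz estimates of the Schr\"odinger equation on $\R^4$. By Bernstein's inequality and scaling,
\[
\|R_{\le N/8}v_N\|_{L^q_tL^4_x}\lesssim N^{1-\frac3q}\|v_N\|_{V^2_S}.
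\]
This implies \eqref{eq:s2} for the remaining part.
\end{proof}

Let $J(h,v,w)=\int_I\int hv\,\partial_1w\,dxdt$. The useful feature of the following bounds is that one factor is measured only in $L^\infty_tL^2_x$.

\begin{prop}\label{prop:t4}
Let $\cL=(TN_2^3)^{2\e}$ and $\|w_{N_3}\|_{V^2_S}\le1$. If $N_1\sim N_2$, then
\begin{equation}\label{eq:t1}
|J(h_{N_1},v_{N_2},w_{N_3})|\lesssim\cL\big(\|h_{N_1}\|_{L^\infty L^2}\|v_{N_2}\|_{V^2_S}+\|h_{N_1}\|_{V^2_S}\|v_{N_2}\|_{L^\infty L^2}\big).
\end{equation}
If $N_1\le2^{-8}N_2$, then
\begin{equation}\label{eq:t2}
|J(P_{\le N_1}h,v_{N_2},w_{N_3})|\lesssim\cL\|P_{\le N_1}h\|_{L^\infty L^2}\|v_{N_2}\|_{V^2_S},
\end{equation}
and the same holds with $h_{N_1}$ in place of $P_{\le N_1}h$. If in addition $\|h_{N_1}\|_{L^\infty L^2}\lesssim1$ and $\|\partial_th_{N_1}\|_{L^\infty L^2}\lesssim N_1^3$, then
\begin{equation}\label{eq:t3}
|J(h_{N_1},v_{N_2},w_{N_3})|\lesssim\cL\,(N_1/N_2)^{\frac1{16}}\|v_{N_2}\|_{V^2_S}.
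\end{equation}
\end{prop}

\begin{proof}
We write $v=v_{N_2}$, $w=w_{N_3}$, and may assume $N_3\lesssim N_2$. By \eqref{eq:s2},
\begin{align}
\sum_{\la_3\le16\la_2}\|Q_{\la_2}v\,\partial_1Q_{\la_3}w\|_{L^1_tL^2_x}&\lesssim\cL\|v\|_{V^2_S},\label{eq:p1}\\
\sum_{\la_2}\sum_{\la_3\le\nu}\|Q_{\la_2}v\,\partial_1Q_{\la_3}w\|_{L^1_tL^2_x}&\lesssim\cL(\nu/N_3)^{\frac12}\|v\|_{V^2_S}\qquad(\nu\le N_3/8).\label{eq:p2}
\end{align}
In \eqref{eq:p1} we took $m=4$ twice. In \eqref{eq:p2} we took $m=\infty$ and $m=2$, and the factor $\la_2^\e$ makes the sum converge.

For \eqref{eq:t1}, we insert $Q_{\la_j}$ and assume by symmetry that $\la_1\le\la_2$. Then $\la_3\le16\la_2$. We put $Q_{\le\la_2}h_{N_1}$ in $L^\infty L^2$ and use \eqref{eq:p1}. In the situation of \eqref{eq:t2}, every contributing term has $\la_3\le16\la_2$ or $\la_3\le8N_1\le N_3/8$. So \eqref{eq:t2} follows from \eqref{eq:p1} and \eqref{eq:p2}.

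To prove \eqref{eq:t3}, let $h=h_{N_1}$, $N=N_2\sim N_3$ and $\|v\|_{V^2_S}=1$. By \eqref{eq:t2} we may assume that $\theta=(N_1/N)^{1/4}$ is small. Put $M=N_1/\theta$ and $\nu=\theta N_1$. We distinguish three cases.

(1) Consider $R_{>M}w$. We may replace $v$ by $R_{>M/8}v$. The terms with $\la_3\le32N_1$ contribute $O(\cL\theta^2)$, by \eqref{eq:p2}. In the others $\la_2\sim\la_3$. There we use \eqref{eq:s1} twice, together with $\|h\|_{L^\infty_tL^2_{x'}L^\infty_{x_1}}\lesssim N_1^{1/2}$. The total is $O(\cL(N_1/M)^{1/2})=O(\cL\theta^{1/2})$.

For the part $R_{\le M}w$, we may assume that $|\xi'|\lesssim M\ll N$ and $|\xi_1|\sim N$ on the Fourier supports of both $v$ and $w$. By \eqref{eq:s2}, their $L^2_tL^4_x$ norms are $O(\cL^{1/2}N^{-1/2})$.

(2) Consider $Q_{\le\nu}h$. Its frequencies satisfy $|\xi'|\ge N_1/4$, so one of $v$ and $w$ carries the projection $R_{>N_1/32}$. We apply \eqref{eq:s1} to that factor, put the other in $L^2_tL^4_x$, and put $Q_{\le\nu}h$ in $L^\infty_tL^2_{x'}L^4_{x_1}$. This gives $O(\cL(\nu/N_1)^{1/4})=O(\cL\theta^{1/4})$.

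(3) Consider $Q_{>\nu}h$. Interacting frequencies $\xi$ of $v$ and $\zeta$ of $w$ satisfy $|\xi_1+\zeta_1|\gtrsim\nu$ and $|\xi+\zeta|\lesssim N_1$. Since $\varphi$ is odd,
\[
|\varphi(\xi)+\varphi(\zeta)|\ge cN^2\nu-CNMN_1\gtrsim N^2\nu .
\]
Outside $I$, we extend $v,w$ by zero and $h$ by its values at the endpoints. Let $L$ be a small multiple of $N^2\nu$, and let $\tau$ denote the temporal frequency. Let $h^\flat$ arise from $h$ by the multiplier $\chi(\tau/L)$, and $v^\flat,w^\flat$ from $v,w$ by $\chi((\tau-\varphi(\xi))/L)$. Then $Q_{>\nu}h^\flat\,v^\flat\partial_1w^\flat$ has integral zero over $\R\times\R^4$. We have
\[
\|h-h^\flat\|_{L^\infty L^2}\lesssim N_1^3/L,\quad\|h^\flat\|_{L^\infty L^4}\lesssim N_1,\quad\|v-v^\flat\|_{L^2_{t,x}}+\|w-w^\flat\|_{L^2_{t,x}}\lesssim L^{-\frac12}.
\]
The last bound follows from $\int\|v(t)-e^{\sigma S}v(t-\sigma)\|_2^2\,dt\lesssim|\sigma|\|v\|_{V^2_S}^2$. Also, $v^\flat$ is an average of the functions $e^{\sigma S}v(\cdot-\sigma)$, so it obeys the same $L^2_tL^4_x$ bound as $v$. Replacing $h,v,w$ successively by $h^\flat,v^\flat,w^\flat$, we bound this case by
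\[
C\cL\frac{N_1^3}L+C\cL^{\frac12}N^{\frac12}N_1L^{-\frac12}\lesssim\cL\theta^7+\cL^{\frac12}\theta^{\frac32}.
\]
This suffices if $\cL\ge\theta^2$. If $\cL<\theta^2$, then $TN^3\le\cL$, and \eqref{eq:t3} follows from the trivial bound $|J|\lesssim TNN_1^2=TN^3\theta^8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:d4}]
By \cite[Theorems 1.1 and 3.1]{HK2}, the problem is locally well-posed in $H^s(\R^4)$ for every $s>0$, by a contraction argument based on a bilinear estimate in $X^{s,b}$. As usual, this yields an existence time depending only on the norm of the data, and persistence of higher regularity. So we may assume $s\le\frac1{16}$. By approximation and time reversal, it suffices to bound $\|u(t)\|_{H^{s/2}}$ for $H^\infty$ solutions and $0\le t\le T_0$, in terms of $T_0$, $\|u_0\|_{H^s}$ and a lower bound for $\|\Phi\|_2-\|u_0\|_2$.

The rescaling $u\mapsto\vartheta^2u(\vartheta^3t,\vartheta x)$ preserves the mass, multiplies the $\dot H^s$ norm by $\vartheta^s$, and replaces $T_0$ by $T=\vartheta^{-3}T_0$. Taking $\vartheta$ small, we may assume that
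\[
\|u_0\|_{\dot H^s}\le\delta:=T^{-\frac s4},
\]
where $\delta$ is as small as we wish. Let $\e=s^2/64$, so that $T^{2\e}=\delta^{-s/8}$. For $I=[0,T']\subset[0,T]$, put $\alpha_N=\|u_N\|_{L^\infty L^2}$ and $X_N=\|u_N\|_{V^2_S}$. We assume
\begin{equation}\label{eq:boot}
\alpha_N\le\delta^{\frac s2}N^{-s}\qquad(N\in2^\Z),
\end{equation}
and we shall deduce $\alpha_N\lesssim\delta^{3s/4}N^{-s}$. By continuity, \eqref{eq:boot} then holds on $[0,T]$ as long as the solution exists. Together with the conservation of mass, this is the required bound.

\emph{Step 1: High frequencies.} By Bernstein's inequality, $\|P_N\partial_1u^2\|_2\lesssim N^3$. Hence $\|\partial_tu_N\|_2\lesssim N^3$ and $X_N\lesssim1+TN^3$. Let $D=2^{11}$. From \eqref{eq:dual} and Proposition \ref{prop:t4} we obtain, for $N\ge1$,
\[
X_N\lesssim\delta N^{-s}+\sum_{N_2\ge N/D}(TN_2^3)^{2\e}X_{N_2}\sum_{N_1\lesssim N_2}\min\big\{\alpha_{N_1},(N_1/N_2)^{\frac1{16}}\big\}.
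\]
By \eqref{eq:boot} and $s\le\frac1{16}$, the inner sum is $O(\delta^{s/4}N_2^{-s/2})$. The numbers $\beta_k=\sup_{N\ge D^k}N^sX_N$ are finite, because $u$ is smooth. They satisfy
\[
\beta_k\le C\delta+C\delta^{\frac s8}\beta_{k-1}\quad(k\ge0),\qquad\beta_{-1}\le CT+\beta_0 .
\]
For small $\delta$, this first gives $\beta_{-1}\lesssim T=\delta^{-4/s}$. By iteration, there is $k=k(s)$ with
\begin{equation}\label{eq:X}
X_N\lesssim\delta N^{-s}\qquad(N\ge D^k).
\end{equation}

\emph{Step 2: The energy.} Let $N_0=D^{k+2}$, $P=P_{\le N_0}$ and $v=Pu$. Note that $N_0$ depends only on $s$. We have
\begin{equation}\label{eq:dE}
\frac d{dt}E(v)=\LR{\partial_1\Delta v,v^2-Pu^2}+2\LR{v\,\partial_1v,v^2-Pu^2}.
\end{equation}
In the cubic term, we decompose the three copies of $u$ dyadically. The triples with $N_{\max}\le N_0/2$ cancel. If one frequency is at most $2^{-8}$ times each of the other two, we sum over it, move $\partial_1$ away from that factor, and use \eqref{eq:t2}. Otherwise, all three are comparable and we use \eqref{eq:t1}. By \eqref{eq:X}, the integral of the cubic term over any subinterval of $I$ is at most
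\[
C\sum_{N\ge1}(TN^3)^{2\e}\delta^2N^{-2s}\lesssim\delta^{\frac32}.
\]

In the quartic term, we write $u=u_{\rm lo}+u_{\rm hi}$ with $u_{\rm lo}=P_{\le N_0/64}u$. The expression $Pu_{\rm lo}\,Pf-P(u_{\rm lo}f)$ vanishes for $f=u_{\rm lo}$, and for any $f$ it has no frequencies in $|\xi|\le N_0/2$. So every non-zero contribution contains $u_{\rm hi}$ at least twice. By \eqref{eq:s2} and \eqref{eq:X},
\[
\|u_{\rm hi}\|_{L^2_tL^4_{x'}L^\infty_{x_1}}\lesssim T^\e\delta .
\]
We put two high factors in this space, including all those inside $Pu^2$. The other two factors have bounded frequencies, and we put them in $L^\infty_tL^4_{x'}L^2_{x_1}$. Since $P$ has an integrable kernel, the quartic term also contributes $O(T^{2\e}\delta^2)=O(\delta^{3/2})$.

The sharp Gagliardo--Nirenberg inequality \cite{We} states that
\[
\|f\|_3^3\le\frac32\frac{\|f\|_2}{\|\Phi\|_2}\|\nabla f\|_2^2 .
\]
Since $\|v\|_2\le\|u_0\|_2<\|\Phi\|_2$, it follows that $E(v)\sim\|\nabla v\|_2^2$. Initially $\|\nabla v(0)\|_2\lesssim\delta$. So \eqref{eq:dE} gives $\|\nabla v\|_2\lesssim\delta^{3/4}$ on $I$, and therefore
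\[
\alpha_N\lesssim\min\{1,\delta^{\frac34}N^{-1}\}\le\delta^{\frac{3s}4}N^{-s}\qquad(N\le N_0/2).
\]
For larger $N$, the bound $\alpha_N\lesssim\delta^{3s/4}N^{-s}$ follows from \eqref{eq:X}.
\end{proof}

\end{document}
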